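\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\ii}{\mathrm{i}}

\title[Exact controllability of Fokker-Planck equations]{Global Exact Controllability of Fokker-Planck Equations by Finitely Many Time-Dependent Controls}
\author{Claude}
\date{Autonomous unpublished manuscript}

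\begin{document}

\begin{abstract}
This article concerns the Fokker-Planck equation
\[
\partial_t\rho-\nu\Delta\rho-\dv\big(\rho B[u]\big)=0,\qquad B[u]=c+u_1b_1+\dots+u_mb_m,
\]
in any dimension $n\ge2$, with a control $u$ that depends on time only. We prove that an integrable control steers every initial density exactly onto a prescribed trajectory, and in particular to equilibrium, in arbitrarily short time. On a closed manifold this holds for analytic fields $b_i$ under a Lie rank condition, which is satisfied by an open and dense set of pairs $(b_1,b_2)$. In every smooth bounded domain with no-flux boundary condition it holds for a finite family of fields that we construct, and for trajectories with smooth controls. The main tool is a theorem of Jackson type on approximation by Lie brackets.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the exact controllability of the Fokker-Planck equation
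\begin{equation}\label{FPintro}
\partial_t\rho-\nu\Delta\rho-\dv\big(\rho B[u]\big)=0,\qquad B[u](x)=c(x)+\sum_{i=1}^m u_ib_i(x),
\end{equation}
in dimension $n\ge2$. The vector fields $c$ and $b_i$ are given, and the control $u$ is a function of time alone.

Equation \eqref{FPintro} governs the distribution of particles that move according to $dX=-B[u](X)\,dt+\sqrt{2\nu}\,dW$. A time-dependent control is a signal sent to the whole population, without knowledge of individual positions. Applications are surveyed in \cite{AB}. The basic question for this model is whether finitely many signals can prescribe the infinitely many degrees of freedom of $\rho$.

Aronna and Tr\"oltzsch \cite{AT} derived first and second order optimality conditions for tracking a given density with such controls. Breiten, Kunisch and Pfeiffer \cite{BKP} used them to accelerate the convergence to equilibrium. These results do not tell whether the target can be attained. Since the equation is smoothing, the natural notion is controllability to trajectories. For controls that also depend on $x$, it is studied by Duprez and Lissy \cite{DL}.

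For time-dependent controls, Alabau-Boussouira, Cannarsa and Urbani \cite{ACU} proved local and semi-global exact controllability to the ground state, with an application to \eqref{FPintro} for $n=1$. For the heat equation with a controlled potential, Duca, Pozzoli and Urbani \cite{DPU} obtained global exact controllability to the ground state on the circle, and approximate controllability on tori of any dimension. These exact results, like those of \cite{BD}, rest on a moment problem for the linearized equation. That method does not extend to \eqref{FPintro} with $n\ge2$. The eigenvalues of the Laplacian then satisfy $\sum_{\lambda_k>0}1/\lambda_k=\infty$, and the heat equation with finitely many scalar inputs is not null controllable \cite{AI}.

For the flows of the $b_i$, without diffusion, Agrachev and Sarychev \cite{AS} showed that approximate controllability follows when the Lie algebra generated by the $b_i$ approximates all vector fields. Recent results on families that generate such algebras can be found in \cite{JC,KMP}.

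We prove that \eqref{FPintro} is globally exactly controllable to trajectories, in any time and in every dimension $n\ge 2$. On closed manifolds, which include periodic boundary conditions, it suffices that the $b_i$ be analytic and satisfy a rank condition of Chow-Rashevskii type. Two generic fields do so (Theorem \ref{MainM}). In a smooth bounded domain with no-flux condition we construct suitable fields, whose number depends only on $n$ (Theorem \ref{MainD}). The hypotheses do not involve $\nu$, $c$ or the spectrum of the operator. To our knowledge, the literature contains no exact controllability result for \eqref{FPintro} with $n\ge2$, not even a local one. Our controls belong to $L^1(0,T;\R^m)$. We do not prove that they can be taken in $L^2$ or $L^\infty$. On closed manifolds, however, controls bounded by $R$ come within $O(1/R)$ of the target (Theorem \ref{ThmOC}).

The proof follows the frequency splitting of Lebeau and Robbiano \cite{LR}, with a time iteration as in \cite{ACU,Ma} and impulses as in \cite{PWX}. In the spirit of Coron's return method \cite{Co}, we act on the low frequencies during short excursions along the flows of the $b_i$. The frequencies up to $N$ must be controlled at a cost far below the dissipation rate $e^{N^2}$. We obtain the cost $e^{N^{5/4}}$ by showing that Lie brackets of length $r$ approximate smooth vector fields almost as well as polynomials of degree $r$. This in turn comes from a Newton iteration inside the Lie algebra, inspired by the Solovay-Kitaev algorithm \cite{DN}.

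Section \ref{S2} introduces the state equation. Section \ref{S3} deals with approximation by Lie brackets, and Section \ref{S4} with the adjoint equation. The main theorems are in Section \ref{S5}, and Section \ref{S6} applies them to optimal control. The Appendix contains the proof of an auxiliary density lemma.

\subsection*{Notation}
We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\Omega)$, and $L^2_0$ for the functions of mean zero. A \emph{density} is a nonnegative element of $L^2(\Omega)$ with integral one. The flow of a vector field $X$ is $e^{tX}$, and $\ad_XY=[X,Y]=X\cdot\nabla Y-Y\cdot\nabla X$. A diffeomorphism $g$ acts on states and on vector fields by
\[
g^*\rho=(\rho\circ g)\operatorname{Jac}g,\qquad g^*Y=(Dg)^{-1}\,Y\circ g.
\]
Thus $\rho(t)=(e^{tX})^*\rho_0$ solves $\partial_t\rho=\dv(\rho X)$, and $\frac{d}{dt}(e^{tX})^*Y=(e^{tX})^*[X,Y]$. The flow of $g^*Y$ is $g^{-1}\circ e^{tY}\circ g$. For integer vectors, $|k|=\sum_j|k_j|$. The constant $C$ may change from line to line.

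\section{The controlled Fokker-Planck equation}\label{S2}

Let $n\ge2$. The set $\Omega$ is either a bounded domain of $\R^n$ with $C^\infty$ boundary $\Gamma$ and unit normal $\nn$, or a \emph{closed manifold}. By the latter we mean a compact connected Riemannian $n$-manifold with $\Gamma=\emptyset$. Let $\nu>0$, and let $c,b_1,\dots,b_m$ be smooth vector fields on $\overline\Omega$ with $b_i\cdot\nn=0$ on $\Gamma$. Set $b[u]=\sum_i u_ib_i$ and $B[u]=c+b[u]$. The state equation is
\begin{equation}\label{FP}
\begin{aligned}
\partial_t\rho-\nu\Delta\rho-\dv\big(\rho B[u]\big)&=0&&\text{in }\Omega\times(0,T),\\
\big(\nu\nabla\rho+\rho B[u]\big)\cdot\nn&=0&&\text{on }\Gamma\times(0,T),\\
\rho(0)&=\rho_0&&\text{in }\Omega.
\end{aligned}
\end{equation}

\begin{remark}
In \cite{AT} one has $m=n$ and $b_i=\beta_i\partial_i$ with scalar functions $\beta_i$. Tangency of the $b_i$ is assumed there for the sufficient optimality conditions. That article treats Lipschitz domains and controls in $L^2$. Our smoother data allow controls in $L^1$.
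\end{remark}

\subsection{Existence and regularity of solutions}

A \emph{weak solution} with source $f$ is a function $\rho\in C([0,T];L^2(\Omega))\cap L^2(0,T;H^1(\Omega))$ such that $\rho(0)=\rho_0$ and
\[
\frac d{dt}(\rho,\varphi)+\int_\Omega\big(\nu\nabla\rho+\rho B[u]\big)\cdot\nabla\varphi\,dx=\langle f,\varphi\rangle\quad\text{for all }\varphi\in H^1(\Omega).
\]

\begin{definition}
A \emph{reference control} is an element of $L^1(0,T;\R^m)$ if $\Gamma=\emptyset$, and of $C^\infty([0,T];\R^m)$ otherwise. A \emph{reference trajectory} is a pair $(\hat\rho,\hat u)$ that solves \eqref{FP}, where $\hat u$ is a reference control and $\hat\rho(0)$ is a density.
\end{definition}

\begin{proposition}\label{WP}
Let $u\in L^1(0,T;\R^m)$, $\rho_0\in L^2(\Omega)$ and $f=f_1+f_2$, with the norms below finite. There is a unique weak solution, and
\begin{equation}\label{energy}
\sup_t\|\rho(t)\|\le C\big(\|\rho_0\|+\|f_1\|_{L^1(0,T;L^2(\Omega))}+\|f_2\|_{L^2(0,T;H^1(\Omega)^*)}\big),
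\end{equation}
where $C$ stays bounded when $\|u\|_{L^1}$ does. If $(\hat\rho,\hat u)$ is a reference trajectory and $t_0>0$, then the functions $\hat\rho(t)$, $t_0\le t\le T$, are densities. They are bounded in every $C^k(\overline\Omega)$ and have a common positive lower bound.
\end{proposition}

\begin{proof}
The flow $\phi_t$ of $-b[u(t)]$ consists of diffeomorphisms of $\overline\Omega$, and it is absolutely continuous in $t$ with values in every $C^k$. The substitution $\tilde\rho=\phi_t^*\rho$ removes the term $b[u]$. It leaves a uniformly parabolic variational problem with coefficients in $C([0,T];C^\infty(\overline\Omega))$, which has a unique solution \cite{LM}. In the original variables the energy identity reads
\[
\frac12\frac d{dt}\|\rho\|^2+\nu\|\nabla\rho\|^2=-(\rho c,\nabla\rho)+\frac12\int_\Omega\rho^2\dv b[u]\,dx+\langle f,\rho\rangle,
\]
and Gronwall's lemma gives \eqref{energy}. For $f=0$, mass and nonnegativity are preserved.

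For a reference control, $\tilde\rho$ is a classical solution for $t>0$ and belongs to $C((0,T];C^\infty(\overline\Omega))$. If $\Gamma=\emptyset$, this follows from the $H^k$ energy estimates, which need no time derivative of the coefficients. Otherwise the coefficients are smooth in $(x,t)$, and \cite{LSU} applies. Positivity follows from the strong maximum principle and Hopf's lemma.
\end{proof}

We denote by $U_u(t,s)$ the solution operator of \eqref{FP} from time $s$ to time $t$.

\subsection{Large controls on short intervals}

For $\ell>0$ let
\[
G_\ell=\Big\{e^{t_1b_{i_1}}\circ\dots\circ e^{t_kb_{i_k}}:\ k\ge1,\ \sum_j|t_j|\le\ell\Big\},\qquad G=\bigcup_{\ell>0}G_\ell .
\]
The next lemma is a standard device of geometric control, used for instance in \cite{DPU}.

\begin{lemma}\label{fast}
Let $\hat u\in L^1(0,T;\R^m)$, $g\in G_\ell$, $\rho\in L^2(\Omega)$, $0\le s<t\le T$ and $\varepsilon>0$. There is a piecewise constant $v$ with $\|v\|_{L^1(s,t)}\le\ell$ and
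\[
\|U_{\hat u+v}(t,s)\rho-U_{\hat u}(t,s)g^*\rho\|\le\varepsilon .
\]
\end{lemma}

\begin{proof}
By \eqref{energy} we may assume that $\rho$ is smooth. Let $v$ run through the $k$ flows that make up $g$ during $(s,s+h)$, and let it vanish afterwards. The solution of $\partial_t\sigma=\dv(\sigma b[v])$, $\sigma(s)=\rho$, satisfies $\sigma(s+h)=g^*\rho$ and is bounded in $H^1(\Omega)$ independently of $h$. It solves the state equation with control $\hat u+v$ and a source $f_1+f_2$, where $\|f_1\|\le C|\hat u|$ and $\|f_2\|_{H^1(\Omega)^*}\le C$. By \eqref{energy}, $U_{\hat u+v}(s+h,s)\rho\to g^*\rho$ as $h\to0$. Also $U_{\hat u}(s+h,s)g^*\rho\to g^*\rho$. It remains to apply $U_{\hat u}(t,s+h)$.
\end{proof}

\section{Approximation by Lie brackets}\label{S3}

Let $\g$ be the Lie algebra generated by $b_1,\dots,b_m$.

We call the family $(b_i)$ \emph{analytic} if some smooth diffeomorphism of $\overline\Omega$ onto a set $M\subset\R^d$ carries the $b_i$ to fields that extend holomorphically to a neighborhood of $M$ in $\mathbb C^d$. Here $M$ is a real analytic submanifold if $\Gamma=\emptyset$, and the closure of a domain of $\R^n$ otherwise. Neither $c$ nor the metric has to be analytic. The statements of this section are invariant under diffeomorphisms, so we identify $\overline\Omega$ with $M$.

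We shall use the following consequence of the Cauchy-Lipschitz theorem and Gronwall's lemma.

\begin{itemize}
\item[(H)] Let $X_1,\dots,X_q$ be holomorphic in a neighborhood $\mathcal O$ of $M$. There are $\ell_0\in(0,1]$ and a smaller neighborhood $\mathcal O'$ with the following property. Let $g$ be a composition of maps $\exp(\sum_at_aX_a)$ whose complex coefficients have total absolute sum at most $\ell_0$, and let $Y$ be holomorphic in $\mathcal O$. Then $g^*Y$ is holomorphic in $x\in\mathcal O'$ and in the coefficients, with a bound independent of $g$.
\end{itemize}

\begin{definition}
An element $Z$ of $\g$, or of its complexification, has \emph{size at most $r$} if $Z=P(b_1,\dots,b_m)$ for a Lie polynomial $P$ of degree at most $r$ whose coefficients, as a noncommutative polynomial, have absolute sum at most $e^r/2$.
\end{definition}

Sizes add under the Lie bracket. If the $Z_j$ have size at most $r$ and $\sum|\lambda_j|\le A$ with $A\ge1$, then $\sum\lambda_jZ_j$ has size at most $r+\log A$. By Dynkin's formula, an element of size at most $r$ can be written as
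\begin{equation}\label{dynkin}
Z=\sum_I\lambda_Ib_I,\qquad \sum_I|\lambda_I|\le e^r,
\end{equation}
where $b_I=\ad_{b_{i_1}}\cdots\ad_{b_{i_k}}b_i$ runs over the brackets with $k+1\le r$.

\begin{definition}
The family $(b_i)$ has the \emph{Jackson property} if it is analytic and, for every integer $s\ge3$, there is $C_s$ such that the following holds. For each $r\ge1$ and each smooth field $X$ that vanishes on $\Gamma$ and satisfies $\|X\|_{C^s}\le1$, there is $Z\in\g$ of size at most $r$ with
\[
\|X-Z\|_{C^1}\le C_s\,r^{2-s}.
\]
\end{definition}

Only large $r$ matter, since $Z=0$ is allowed. We use Jackson's theorem in this form: a function $f\in C^s$ on a torus, or with compact support in a cube, admits a trigonometric, respectively algebraic, polynomial $P$ of degree at most $N$ with $\|f-P\|_{C^1}\le C_sN^{1-s}\|f\|_{C^s}$. See \cite{BBL} for the algebraic case.

\subsection{Bounded domains}

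Here, and in \eqref{double} below, we exploit the identity
\begin{equation}\label{KK}
[X,fZ]-[fX,Z]=(Xf)Z+(Zf)X,
\end{equation}
familiar from the theory of the density property \cite{KK}.

\begin{proposition}\label{JD}
Every smooth bounded domain of $\R^n$, $n\ge2$, carries a family of tangent fields with the Jackson property. Their number depends only on $n$.
\end{proposition}

\begin{proof}
Approximate a defining function of $\Omega$ in $C^1$ by a polynomial. After a diffeomorphism we may then assume that a polynomial $\phi$ is positive in $\Omega$ and vanishes on $\Gamma$, with $\nabla\phi\ne0$ there. Put
\[
\Pi=I-\frac{\nabla\phi\,\nabla\phi^\top}{\phi^2+|\nabla\phi|^2}.
\]
The columns $\Pi e_a$ are tangent to $\Gamma$. Since $\Pi\ge0$ and $\operatorname{tr}\Pi\ge n-1\ge1$, the matrix $(\operatorname{tr}\Pi)I+\Pi$ has an inverse $(q_{ji})$ that is analytic near $\overline\Omega$. As control fields we take
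\[
\phi\,x^\alpha e_i\quad(|\alpha|\le1),\qquad X_{\beta jia}=x^\beta q_{ji}\,\Pi e_a\quad(|\beta|=2).
\]
By \eqref{KK}, for every multi-index $\alpha$,
\[
\sum_{a,j}\Big([X_{\beta jia},\,x_a\phi\,x^\alpha e_j]-[x_aX_{\beta jia},\,\phi\,x^\alpha e_j]\Big)=\phi\,x^{\alpha+\beta}e_i .
\]
By induction, $\phi\,x^\alpha e_i$ belongs to $\g$ and has size at most $C(1+|\alpha|)$.

If $X$ vanishes on $\Gamma$ and $\|X\|_{C^s}\le1$, then $\|X/\phi\|_{C^{s-1}}\le C$. Extend $X/\phi$ to a cube and approximate it within $CN^{2-s}$ in $C^1$ by a polynomial field $P$ of degree $N$. Since $P$ is bounded on the cube, its coefficients have absolute sum at most $C^N$. Hence $\phi P$ has size at most $CN$, and the claim follows.
\end{proof}

\subsection{The rank condition on closed manifolds}

For the rest of this section, $\Omega=M$ is a closed manifold.

\begin{assumption}\label{rank}
The family $(b_i)$ is analytic, and
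\begin{itemize}
\item[(i)] for each $x\in M$, every $2$-jet of a vector field at $x$ is the jet of an element of $\g$;
\item[(ii)] for all $x\ne y$, the map $Z\mapsto(Z(x),Z(y))$ from $\g$ to $T_xM\times T_yM$ is onto.
\end{itemize}
\end{assumption}

The next statement is obtained by the transversality argument of Lobry \cite{Lo} and of \cite{AS}.

\begin{proposition}\label{generic}
Assumption \ref{rank} holds on a subset that is open and dense for the $C^\infty$ topology in each of the following classes:
\begin{itemize}
\item[(a)] the $m$-tuples of analytic fields on $M$, for any $m\ge2$;
\item[(b)] the families $b_i=\beta_i\partial_i$, $i=1,\dots,n$, on the torus $\mathbb T^n$, with positive analytic functions $\beta_i$.
\end{itemize}
\end{proposition}

\begin{proof}
By compactness, finitely many brackets realize (i), and they still do so after a small perturbation. Uniform surjectivity on $1$-jets gives (ii) for $0<\dist(x,y)<\delta$, with $\delta$ independent of the perturbation. The remaining pairs form a compact set. So (i) and (ii) together are open among smooth families. Since analytic fields are dense, it suffices to prove density among smooth families.

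(a) We may take $m=2$. Put $Z_j=\ad_{b_1}^{3j}b_2$ for $1\le j\le L$. Where $b_1(x)\ne0$, the map from the $(3L+2)$-jet of $(b_1,b_2)$ at $x$ to the $2$-jets of $Z_1,\dots,Z_L$ is a submersion. Indeed, in coordinates with $b_1=\partial_1$, these jets consist of the distinct Taylor coefficients $\partial^\alpha\partial_1^{3j}b_2(x)$, $|\alpha|\le2$.

Consider the pairs of jets at points $x\ne y$, with $b_1$ nonzero at both, for which the $Z_j$ do not span the product of the two spaces of $2$-jets. For large $L$ they form a finite union of submanifolds of codimension greater than $2n$. By the multijet transversality theorem \cite{GG}, a residual set of pairs of fields avoids them. The same is true with $b_1+\lambda b_2$, $\lambda=1,2$, in place of $b_1$. Generically $b_1$ and $b_2$ have no common zero. Then, given $x$ and $y$, one of the fields $b_1+\lambda b_2$, $\lambda=0,1,2$, vanishes at neither point.

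(b) For $i\ge2$, the field $\ad_{b_1}^kb_i$ takes values in the span of $\partial_1$ and $\partial_i$. By induction it equals
\[
\beta_1^k(\partial_1^k\beta_i)\,\partial_i-\beta_1^{k-1}\beta_i(\partial_1^{k-1}\partial_i\beta_1)\,\partial_1,
\]
plus terms that contain only derivatives of order less than $k$. Because of this triangular structure, the $2$-jets of the fields $\ad_{b_1}^{3j}b_i$ again define a submersion. As in (a), they generically span the $2$-jets at $x$ and $y$ of all fields with values in that plane. Now let $i$ vary.
\end{proof}

\begin{remark}\label{example}
An explicit pair on $\mathbb T^n$ is a constant force $b_1=\omega$ with rationally independent components, together with $b_2=\nabla\sum_{|k|\le3}\cos(k\cdot x)$. The operator $\ad_{b_1}$ separates the Fourier modes. Hence $\nabla P\in\g$ for every real trigonometric polynomial $P$ with frequencies $|k|\le3$, and such $P$ have arbitrary $3$-jets.

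At any point, the leading terms of elements of $\g$ therefore include the constant fields and the symmetric linear fields. By taking brackets, they include all linear fields. The quadratic leading terms form a $\mathfrak{gl}_n$-module that contains $x_1^2\partial_1$. It thus contains all fields $(\xi\cdot x)^2w$ with $\xi\cdot w=1$, and these span. This gives (i). For (ii), if $x_i\ne y_i$, take $P(z)=(1-\cos(z_i-x_i))Q(z)$ with $Q$ of degree one.
\end{remark}

\subsection{The Jackson property under the rank condition}

The iteration below is started by the following qualitative fact, whose proof is given in the Appendix.

\begin{lemma}\label{dense}
Under Assumption \ref{rank}, $\g$ is dense in the space of continuous vector fields.
\end{lemma}

We may suppose that $M\subset(-1,1)^d\subset\mathbb T^d$. Let $Y_a$ be the orthogonal projection of the unit vector $e_a$ onto $TM$, and let $\chi_k(x)=e^{\ii k\cdot x}$ for $k\in\mathbb Z^d$. For $1\le\sigma\le2$, let $\A_\sigma$ be the Banach space of complex vector fields on $M$ with finite norm
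\[
|X|_\sigma=\inf\Big\{\sum_{k,a}|\lambda_{k,a}|e^{\sigma|k|^{1/2}}:\ X=\sum_{k,a}\lambda_{k,a}\chi_kY_a\Big\}.
\]
It embeds in $C^1$, and $|\chi_kX|_\sigma\le e^{\sigma|k|^{1/2}}|X|_\sigma$.

Suppose that $|\partial^\alpha X|\le AC^{|\alpha|}(\alpha!)^{3/2}$ in a finite analytic atlas. Then $|X|_2\le C'A$. To see this, write $X=\sum_a(X\cdot e_a)Y_a$ and extend the coefficients to $\mathbb T^d$ by the nearest point projection and a cutoff of Gevrey class $3/2$. Their Fourier coefficients are $O(Ae^{-\epsilon|k|^{2/3}})$ for some $\epsilon>0$. In particular, analytic fields belong to $\A_2$.

Choose $X_1,\dots,X_q\in\g$ that span every tangent space, and put $g_t=\exp(\sum_at_aX_a)$. Let $\kappa\ge0$ be a function of Gevrey class $3/2$ on $\R^q$, with integral one and support in a small ball around $0$. Define
\[
S_hX=\int\kappa(t)\,g_{ht}^*X\,dt,\qquad0<h\le1 .
\]
In an analytic chart, $g_{ht}(x)=x+h\Psi(x,h,t)$, where $\Psi$ is analytic up to $h=0$ and $\partial_t\Psi(x,h,0)$ has rank $n$. If the support of $\kappa$ is small, we can replace $n$ of the variables $t_a$ by $z=\Psi$ and integrate out the others. This gives
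\begin{equation}\label{kernel}
S_hX(x)=h^{-n}\int\mathcal K\Big(x,h,\frac{y-x}h\Big)X(y)\,dy,
\end{equation}
with a matrix $\mathcal K$ of Gevrey class $3/2$ that has compact support in its last variable. Consequently
\begin{equation}\label{smooth}
|\partial^\alpha S_hX|\le C^{|\alpha|+1}(\alpha!)^{3/2}h^{-|\alpha|}\|X\|_{C^0}.
\end{equation}

\begin{lemma}\label{gevrey}
Under Assumption \ref{rank}, every analytic field $Y$ lies in the closure of $\g+\ii\g$ in $\A_2$.
\end{lemma}

\begin{proof}
If $Z\in\g$ and $t\in\operatorname{supp}\kappa$, then by (H) the Lie series of $g_{ht}^*Z$ converges uniformly on a complex neighborhood of $M$, hence in $\A_2$. Its terms lie in $\g$, so $S_hZ$ lies in the closure. By \eqref{smooth}, $S_h\colon C^0\to\A_2$ is continuous. Lemma \ref{dense} shows that $S_hY$ lies in the closure too. Finally, $S_hY\to Y$ in $\A_2$ as $h\to0$, again by (H).
\end{proof}

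We say that a family $(Z_{k,a})$ in $\g+\ii\g$ is \emph{of type $(r,\sigma,\eta)$} if each member has size at most $r$ and $|\chi_{-k}Z_{k,a}-Y_a|_\sigma\le\eta$. The index $a$ always runs from $1$ to $d$.

\begin{lemma}\label{doubling}
There is $C_1\ge1$ with the following property. Let $J\ge1$ be an integer, $r\ge1$, $1+2^{-J/4}\le\sigma\le2$ and $\eta\le e^{-C_1J^2}$. Then every family of type $(r,\sigma,\eta)$ indexed by $|k|\le4$ extends to a family indexed by $|k|\le2^J+3$ of type
\[
\big(C_12^Jr,\ \sigma-2^{-J/4},\ e^{C_1J^2}\eta\big).
\]
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{br}
[\chi_kY_a,\chi_lY_b]=\chi_{k+l}\big([Y_a,Y_b]+\ii(l\cdot Y_a)Y_b-\ii(k\cdot Y_b)Y_a\big).
\end{equation}
Since $\sum_ae_a\cdot Y_a=n$ and $\sum_a(e_a\cdot Y_b)Y_a=Y_b$, it follows that
\begin{equation}\label{double}
\chi_{k+l}Y_b=\frac1{\ii(n+1)}\sum_{a=1}^d\Big([\chi_kY_a,\chi_lY_b]-[\chi_{k+e_a}Y_a,\chi_{l-e_a}Y_b]\Big).
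\end{equation}
The parenthesis in \eqref{br} is a combination of finitely many fixed analytic fields, with coefficients $O(1+|k|+|l|)$. Expand $P,Q\in\A_\sigma$, and use the subadditivity of $|k|^{1/2}$ and the bound $te^{-\delta\sqrt t}\le C\delta^{-2}$. For $1\le\sigma-\delta<\sigma\le2$ we obtain
\begin{equation}\label{bil}
\big|\chi_{-k-l}[\chi_kP,\chi_lQ]\big|_{\sigma-\delta}\le C\big(\delta^{-2}+|k|+|l|\big)|P|_\sigma|Q|_\sigma .
\end{equation}

Take $\delta=2^{-J/4}/J$, so that $\delta^{-2}\le C2^J$. Suppose that the family has been extended to $|k|\le2^j+3$, with type $(r_j,\sigma-j\delta,\eta_j)$, where $j<J$ and $\eta_j\le1$. A new frequency of length at most $2^{j+1}+3$ can be split as $k+l$ with $|k|,|l|\le2^j+2$. Define $Z_{k+l,b}$ by the right-hand side of \eqref{double}, with each field $\chi_{k'}Y_{a'}$ replaced by $Z_{k',a'}$. By bilinearity and \eqref{bil}, we can take
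\[
r_{j+1}=2r_j+\log(2d),\qquad\eta_{j+1}=C2^J\eta_j .
\]
For $C_1$ large, $(C2^J)^J\eta\le e^{C_1J^2}\eta\le1$. Hence all $J$ steps can be carried out, and they give the stated type.
\end{proof}

\begin{theorem}\label{JM}
Assumption \ref{rank} implies the Jackson property.
\end{theorem}

\begin{proof}
\textbf{1) Newton iteration for the low modes.} Fix a large integer $J_0$. For $J\ge J_0$ put
\[
\eta_J=\exp(-2^{J/4}),\qquad\sigma_J=2-\sum_{J_0\le j<J}2^{-j/4}\ge\frac32 .
\]
We construct families of type $(r_J,\sigma_J,\eta_J)$ indexed by $|k|\le4$. For $J=J_0$, Lemma \ref{gevrey} provides one, with some finite $r_{J_0}\ge1$.

Given the family at step $J$, extend it by Lemma \ref{doubling}. For $|k|\le4$ write
\[
Z_{k,a}-\chi_kY_a=\sum_{l,b}\lambda_{l,b}\chi_lY_b,\qquad\sum_{l,b}|\lambda_{l,b}|e^{\sigma_J|l|^{1/2}}\le C\eta_J,
\]
and set $Z'_{k,a}=Z_{k,a}-\sum_{|l|\le2^J}\sum_b\lambda_{l,b}Z_{l,b}$. Then
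\[
Z'_{k,a}-\chi_kY_a=\sum_{|l|\le2^J}\sum_b\lambda_{l,b}\chi_l\big(Y_b-\chi_{-l}Z_{l,b}\big)+\sum_{|l|>2^J}\sum_b\lambda_{l,b}\chi_lY_b .
\]
In $\A_{\sigma_{J+1}}$, the first sum has norm at most $Ce^{C_1J^2}\eta_J^2$. The second has norm at most $C\eta_J\exp(-2^{-J/4}2^{J/2})=C\eta_J^2$. These constants do not depend on $r_{J_0}$. As $\eta_{J+1}=\eta_J^{2^{1/4}}$, the new family has the required accuracy if $J_0$ was chosen large enough. Its size is at most $r_{J+1}=C_12^Jr_J+1$. Therefore $r_J\le e^{CJ^2}$.

\textbf{2) The high modes.} Let $N=2^L$ with $L$ large, and take $J=\lceil12\log_2L\rceil$, so that $\eta_J\le e^{-L^3}$. Apply Lemma \ref{doubling}, with $L$ in place of $J$, to the family of step $J$. For $|k|\le N$ we get elements of size at most $C_1N\exp(C\log^2L)=N^{1+o(1)}$ with
\[
\|Z_{k,a}-\chi_kY_a\|_{C^1}\le CN\exp(C_1L^2-L^3).
\]
This bound decays faster than any power of $N$.

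\textbf{3) Conclusion.} Let $\|X\|_{C^s}\le1$. Extend the functions $X\cdot e_a$ to $\mathbb T^d$ and apply Jackson's theorem. We find a field $\sum_{|k|\le N}\sum_a\lambda_{k,a}\chi_kY_a$ within $CN^{1-s}$ of $X$ in $C^1$, with $\sum|\lambda_{k,a}|\le CN^d$. The real part $Z$ of $\sum\lambda_{k,a}Z_{k,a}$ has size at most $N^{1+o(1)}$, and $\|X-Z\|_{C^1}\le CN^{1-s}$. Given a large $r$, choose for $N$ the largest power of $2$ below $r^{(s-2)/(s-1)}$.
\end{proof}

\section{The adjoint equation}\label{S4}

Fix a reference trajectory $(\hat\rho,\hat u)$. From now on, constants may depend on it. The operator in \eqref{FP} is in general neither autonomous nor self-adjoint, so we replace its spectral subspaces by singular subspaces. To estimate their frequencies we use the adjoint equation
\begin{equation}\label{adj}
-\partial_tp-\nu\Delta p+B[\hat u]\cdot\nabla p=0,\qquad\partial_\nn p=0\ \text{ on }\Gamma,
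\end{equation}
and the Dirichlet quotient of Bardos and Tartar \cite{BT}. As in Proposition \ref{WP}, solutions of \eqref{adj} are smooth in $x$ before the terminal time.

\begin{proposition}\label{slow}
There are constants $C_2,C$ with the following property. Let $0\le t<t+\tau\le T$, $K\ge1$ and $N=C_2(K/\tau)^{1/2}$. Then there is a subspace $F\subset L^2_0\cap H^1(\Omega)$, with orthogonal projection $P_F$, such that
\begin{gather}
\dim F\le CN^n,\qquad\|\nabla f\|\le N\|f\|\quad\text{for all }f\in F,\label{F1}\\
\|U_{\hat u}(t+\tau,t)z\|\le C\|P_Fz\|+e^{-K}\|z\|\quad\text{for all }z\in L^2_0.\label{F2}
\end{gather}
\end{proposition}

\begin{proof}
The restriction $U$ of $U_{\hat u}(t+\tau,t)$ to $L^2_0$ is compact. Let $F$ be spanned by the eigenvectors of $U^*U$ with eigenvalue at least $e^{-2K}$. Then \eqref{F2} holds, and every $f\in F$ has the form $U^*q$ with $q\in L^2_0$ and $\|q\|\le e^K\|f\|$.

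Let $f\ne0$, and let $p$ solve \eqref{adj} with $p(t+\tau)=q$. Denote by $w(s)$ the function $p(t+\tau-s)$ minus its mean. Then $w(0)=q$ and $w(\tau)=f$. Moreover $w(s)\ne0$ for $0\le s\le\tau$, since a solution of \eqref{adj} that becomes constant stays constant. Put
\[
E=\|w\|^2,\qquad\Lambda=\|\nabla w\|^2/E,\qquad R=\Delta w+\Lambda w .
\]
As $R$ is orthogonal to $w$ and to the constants,
\[
\tfrac12E\Lambda'=-(R,w')=-\nu\|R\|^2+(R,c\cdot\nabla w)+(R,b[\hat u]\cdot\nabla w).
\]
The sum of the first two terms is at most $C\|\nabla w\|^2$. The last one is at most $C|\hat u|\,\|\nabla w\|^2$, by integration by parts, because $\partial_\nn w=0$ and the $b_i$ are tangent. Hence $\Lambda'\le C(1+|\hat u|)\Lambda$, and $\Lambda(\tau)\le C\Lambda(s)$ for $0<s\le\tau$. In the same way, $E'\le-\nu\Lambda E+C(1+|\hat u|)E$. Therefore
\[
\tau\Lambda(\tau)\le C\int_0^\tau\Lambda\,ds\le C\Big(1+\log\frac{E(0)}{E(\tau)}+C\Big)\le C_2^2K .
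\]
This is the second inequality in \eqref{F1}. The first follows from it by the min-max principle and Weyl's bound for the eigenvalues of the Neumann Laplacian.
\end{proof}

\section{Exact controllability}\label{S5}

Up to and including Theorem \ref{MainJ}, we assume that $(b_i)$ has the Jackson property.

We need a linear right inverse $\mathcal R$ of the divergence. For smooth $\psi\in L^2_0$ it should satisfy
\begin{equation}\label{Rinv}
\dv\mathcal R\psi=\psi,\qquad\mathcal R\psi=0\text{ on }\Gamma,\qquad\|\mathcal R\psi\|_{C^s}\le C_s\|\psi\|_{H^{s+n}}.
\end{equation}
Solve $\Delta w=\psi$, $\partial_\nn w=0$, and put $Y=\nabla w$. If $\Gamma=\emptyset$, take $\mathcal R\psi=Y$. Otherwise choose a smooth $\zeta$ with $\zeta=0$ and $\nabla\zeta=\nn$ on $\Gamma$. The field with components $\sum_j\partial_j\big(\zeta(Y_i\partial_j\zeta-Y_j\partial_i\zeta)\big)$ is divergence free and equals $Y$ on $\Gamma$. Subtracting it from $Y$ gives $\mathcal R\psi$.

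\subsection{An observability inequality}

Let $\ell_0$ be the constant of (H) for $b_1,\dots,b_m$.

\begin{lemma}\label{twoconst}
There are $C$ and $\vartheta\in(0,1)$ with the following property. Let $\mu$ be a linear functional of norm at most one on the $C^1$ vector fields, let $0<\ell\le\ell_0$, and put
\[
\theta=\sup\big\{|\mu(g^*b_i)|:\ g\in G_\ell,\ 1\le i\le m\big\}.
\]
Then $|\mu(Z)|\le C(4er/\ell)^r\theta^\vartheta$ for every $Z\in\g$ of size at most $r$, $r\ge1$.
\end{lemma}

\begin{proof}
Note that $\theta\le C$. By \eqref{dynkin}, it suffices to show that $|\mu(b_I)|\le C(4k/\ell)^k\theta^\vartheta$ for $b_I=\ad_{b_{i_1}}\cdots\ad_{b_{i_k}}b_i$ with $k\ge1$. By (H), the function
\[
\Phi(t_1,\dots,t_k)=\mu\big((e^{t_1b_{i_1}})^*\cdots(e^{t_kb_{i_k}})^*b_i\big)
\]
is holomorphic for $\sum|t_j|\le\ell$, with a bound $C$ independent of $I$. At real points it is bounded by $\theta$. The alternating sum
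\[
\varphi(z)=\sum_{\omega\in\{0,1\}^k}(-1)^{k-|\omega|}\Phi(z\omega)
\]
retains only the monomials of $\Phi$ that contain all $k$ variables. Hence $\varphi(z)=\mu(b_I)z^k+O(z^{k+1})$. We have $|\varphi|\le C2^k$ on the disc $|z|\le\ell/k$, and $|\varphi|\le2^k\theta$ on its real diameter. The two-constants theorem, applied in each half-disc, gives $|\varphi|\le C2^k\theta^\vartheta$ for $|z|\le\ell/(2k)$, with an absolute constant $\vartheta$. Cauchy's estimate ends the proof.
\end{proof}

\begin{proposition}\label{obs}
There is $N_0$ with the following property. If $N\ge N_0$, $t\in[T/2,T]$, and $f\in L^2_0$ satisfies $\|\nabla f\|\le N\|f\|$, then
\[
\|f\|\le e^{N^{5/4}}\sup\Big\{\big|\big(f,\dv(\hat\rho(t)\,g^*b_i)\big)\big|:\ g\in G_{N^{-n-1}},\ 1\le i\le m\Big\}.
\]
\end{proposition}

\begin{proof}
Let $\|f\|=1$ and denote the supremum by $\theta$. By Proposition \ref{WP}, the functional $\mu(X)=(f,\dv(\hat\rho(t)X))$ has norm at most $C$ on $C^1$.

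Let $\psi$ be the projection of $f$ onto the Neumann eigenfunctions with eigenvalue at most $4N^2$. Then $(f,\psi)\ge3/4$, and $\|\psi\|_{H^k}\le C_kN^k$ for all $k$. By \eqref{Rinv}, the field $X=\mathcal R\psi/\hat\rho(t)$ vanishes on $\Gamma$ and satisfies
\[
\mu(X)\ge\tfrac34,\qquad A:=\|X\|_{C^s}\le C_sN^{s+n}.
\]
Apply the Jackson property to $X/A$, with $s=8n+19$ and $r=N^{9/8}$. We obtain $Z$ of size at most $r$ such that
\[
\|X-AZ\|_{C^1}\le CN^{s+n}r^{2-s}=CN^{-1/8}.
\]
Thus $A\mu(Z)\ge1/2$ for large $N$, and Lemma \ref{twoconst} yields
\[
\tfrac12\le CN^{s+n}\big(4erN^{n+1}\big)^r\theta^\vartheta .
\]
Hence $\theta\ge\exp(-CN^{9/8}\log N)\ge\exp(-N^{5/4})$ for large $N$.
\end{proof}

\subsection{Local exact controllability}

\begin{proposition}\label{step}
There are $K_0$ and $C$ with the following property. Let $K\ge K_0$, $\tau=K^{-1/3}$ and $T/2\le t\le T-\tau$. Let $\rho$ be a density with $\|\rho-\hat\rho(t)\|\le e^{-K}$. Then there is a piecewise constant $v$ such that
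\[
\|v\|_{L^1(t,t+\tau)}\le CK^{-2/3},\qquad\|U_{\hat u+v}(t+\tau,t)\rho-\hat\rho(t+\tau)\|\le e^{-3K/2}.
\]
\end{proposition}

\begin{proof}
Write $\delta=e^{-K}$, $\hat\rho=\hat\rho(t)$ and $z=\rho-\hat\rho\in L^2_0$. Let $F$ and $N=C_2K^{2/3}$ be given by Proposition \ref{slow}.

\textbf{1) Choice of a diffeomorphism.} Consider the convex hull in $F$ of the vectors $\pm P_F\dv(\hat\rho\,g^*b_i)$, with $g\in G_{N^{-n-1}}$. By Proposition \ref{obs} and the separation theorem, it contains the open ball of radius $e^{-N^{5/4}}$. By Carath\'eodory's theorem, there are $q\le\dim F+1$ fields $V_j=\pm g_j^*b_{i_j}$, with $g_j\in G_{N^{-n-1}}$, and numbers $\lambda_j\ge0$ such that
\begin{equation}\label{cancel}
P_F\Big(z+\sum_{j=1}^q\lambda_j\dv(\hat\rho V_j)\Big)=0,\qquad a:=\sum_{j=1}^q\lambda_j\le2\delta e^{N^{5/4}}\le\delta e^{CK^{5/6}}.
\end{equation}
In particular $a\le1$ for large $K_0$. Put $g=e^{\lambda_1V_1}\circ\dots\circ e^{\lambda_qV_q}$. Since $e^{\lambda_jV_j}=g_j^{-1}\circ e^{\pm\lambda_jb_{i_j}}\circ g_j$, we have $g\in G_\ell$ with
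\[
\ell=2qN^{-n-1}+a\le CK^{-2/3}.
\]

\textbf{2) Effect of the diffeomorphism.} The map $g^*$ is the solution operator over $[0,a]$ of $\partial_s\sigma=\dv(\sigma V(s))$, where $V(s)$ equals $V_j$ on an interval of length $\lambda_j$. The $V_j$ are tangent to $\Gamma$ and uniformly bounded in $C^2$. Hence this equation is uniformly well posed in $L^2$, $H^1$ and $H^2$. For the datum $\hat\rho$ we get $\|\sigma(s)-\hat\rho\|_{H^1}\le Cs$, and therefore
\[
\Big\|g^*\hat\rho-\hat\rho-\sum_j\lambda_j\dv(\hat\rho V_j)\Big\|\le Ca^2 .
\]
For the datum $z$ we have $\|\sigma(s)\|\le C\delta$. By \eqref{F1}, for $f\in F$,
\[
|(f,g^*z-z)|=\Big|\int_0^a\big(V(s)\cdot\nabla f,\sigma(s)\big)\,ds\Big|\le CaN\delta\|f\|.
\]
Together with \eqref{cancel}, these bounds show that $z^+=g^*\rho-\hat\rho\in L^2_0$ satisfies
\[
\|P_Fz^+\|\le C(a^2+aN\delta),\qquad\|z^+\|\le C(a+\delta).
\]

\textbf{3) Dissipation.} By \eqref{F2}, for $K_0$ large,
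\[
\|U_{\hat u}(t+\tau,t)z^+\|\le C(a^2+aN\delta+\delta^2)\le\delta^2e^{CK^{5/6}}\le\tfrac12\delta^{3/2}.
\]
Lemma \ref{fast}, with $\varepsilon=\frac12\delta^{3/2}$, provides $v$.
\end{proof}

\begin{corollary}\label{local}
There are $K_1$ and $C$ with the following property. If $K\ge K_1$ and $\rho$ is a density with $\|\rho-\hat\rho(T/2)\|\le e^{-K}$, then $U_{\hat u+v}(T,T/2)\rho=\hat\rho(T)$ for some $v$ with $\|v\|_{L^1}\le CK^{-2/3}$.
\end{corollary}

\begin{proof}
Put $K^{(j)}=(3/2)^jK$, $t_0=T/2$ and $t_{j+1}=t_j+(K^{(j)})^{-1/3}$. For $K_1$ large, the $t_j$ increase to some $t_*\le T$. Apply Proposition \ref{step} successively on the intervals $(t_j,t_{j+1})$, and set $v=0$ after $t_*$. Then
\[
\|v\|_{L^1}\le C\sum_j(K^{(j)})^{-2/3}\le CK^{-2/3}.
\]
By Proposition \ref{WP}, the resulting state is continuous with values in $L^2(\Omega)$. At time $t_j$ it lies within $\exp(-K^{(j)})$ of $\hat\rho(t_j)$. So it coincides with $\hat\rho$ at time $t_*$, and hence on $[t_*,T]$.
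\end{proof}

\subsection{Global exact controllability}

The following lemma combines Moser's construction \cite{Mo} with the approximation argument of \cite{AS}.

\begin{lemma}\label{moser}
If $\rho,\rho'$ are smooth positive densities on $\overline\Omega$, then $\inf_{g\in G}\|g^*\rho-\rho'\|=0$.
\end{lemma}

\begin{proof}
Let $\overline G$ be the closure of $G$ in the group of $C^1$ diffeomorphisms of $\overline\Omega$. It contains the flows of the fields $g^*b_i$, $g\in G$. By the Lie-Trotter formula, it contains the flows of their linear combinations. Taking difference quotients, we see that these combinations approximate every element of $\g$ in $C^1$. By the Jackson property, they approximate every smooth field that vanishes on $\Gamma$. Hence $\overline G$ contains the flows of such fields. By piecewise constant approximation, the fields may also depend on time.

Put $\sigma_s=(1-s)\rho+s\rho'$ and $X_s=\mathcal R(\rho'-\rho)/\sigma_s$. Then $\partial_s\sigma_s=\dv(\sigma_sX_s)$, so the flow $\phi_s$ of $-X_s$ satisfies $\phi_s^*\sigma_s=\rho$. Thus $\rho'=(\phi_1^{-1})^*\rho$ with $\phi_1^{-1}\in\overline G$, and the claim follows.
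\end{proof}

\begin{theorem}\label{MainJ}
Let $(b_i)$ have the Jackson property, let $T>0$, and let $(\hat\rho,\hat u)$ be a reference trajectory. For every density $\rho_0$ there is $u\in L^1(0,T;\R^m)$ such that the solution of \eqref{FP} satisfies $\rho(T)=\hat\rho(T)$. If $\delta=\|\rho_0-\hat\rho(0)\|>0$ is small enough, $u$ can be chosen with
\[
\|u-\hat u\|_{L^1}\le C|\log\delta|^{-2/3}.
\]
\end{theorem}

\begin{proof}
Use the control $\hat u$ on $(0,T/4)$. By Proposition \ref{WP}, $\rho(T/4)$ and $\hat\rho(T/4)$ are smooth and positive. Lemmas \ref{moser} and \ref{fast} give a control on $(T/4,T/2)$ for which $\|\rho(T/2)-\hat\rho(T/2)\|\le e^{-K_1}$. Then apply Corollary \ref{local}. If $\delta$ is small, use $\hat u$ on all of $(0,T/2)$ instead. By \eqref{energy}, Corollary \ref{local} applies with $K=|\log\delta|-C$.
\end{proof}

The two main results of the article follow.

\begin{theorem}[Closed manifolds]\label{MainM}
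Let $\Omega$ be a closed manifold of dimension $n\ge2$, and let Assumption \ref{rank} hold. Let $\nu>0$, $T>0$ and the smooth field $c$ be arbitrary. For any two densities $\rho_0,\hat\rho_0$ and any $\hat u\in L^1(0,T;\R^m)$, there is $u\in L^1(0,T;\R^m)$ such that
\[
U_u(T,0)\rho_0=U_{\hat u}(T,0)\hat\rho_0 .
\]
In particular, this holds for an open and dense set of pairs of analytic fields $(b_1,b_2)$.
\end{theorem}

\begin{proof}
Combine Theorems \ref{JM} and \ref{MainJ} with Proposition \ref{generic}.
\end{proof}

\begin{theorem}[No-flux boundary condition]\label{MainD}
For each $n\ge2$ there is an integer $m$ such that every smooth bounded domain of $\R^n$ carries smooth tangent fields $b_1,\dots,b_m$ with the following property. Let $\nu>0$, $T>0$ and the smooth field $c$ be arbitrary. For any two densities $\rho_0,\hat\rho_0$ and any smooth control $\hat u$, there is $u\in L^1(0,T;\R^m)$ such that $U_u(T,0)\rho_0=U_{\hat u}(T,0)\hat\rho_0$.
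\end{theorem}

\begin{proof}
Combine Proposition \ref{JD} and Theorem \ref{MainJ}.
\end{proof}

\begin{remark}
For $c=\nabla V$ and $\hat u=0$, both theorems say that the Gibbs density, proportional to $e^{-V/\nu}$, can be reached exactly from every density in any time. The usual condition that $\g$ span each tangent space would not be enough. If $c=0$ and $b_i=\partial_i$ on $\mathbb T^n$, the control has no effect on the moduli of the Fourier coefficients of $\rho$.
\end{remark}

\section{The optimal control problem}\label{S6}

In this section $\Omega$ is a closed manifold and Assumption \ref{rank} holds. By Proposition \ref{generic}(b), this covers the control structure of \cite{AT} on the torus, for generic positive analytic coefficients.

\begin{corollary}
The reachable set $\mathcal E=\{U_u(T,0)\rho_0:\ u\in L^1(0,T;\R^m)\}$ depends neither on $T>0$ nor on the density $\rho_0$. It is dense in the set of all densities.
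\end{corollary}

\begin{proof}
Let a trajectory on $[0,T']$ be given, and put $\tau=\min\{T,T'\}$. Starting from $\rho_0$, use the control $0$ until time $T-\tau$. Then apply Theorem \ref{MainM} to the last piece, of duration $\tau$, of the given trajectory. This proves the first claim. The second follows from Lemmas \ref{moser} and \ref{fast}, applied on a short final interval.
\end{proof}

Consider the problem of \cite{AT} with terminal tracking, regularization weight $\gamma>0$ and control bound $R\ge1$. Its optimal value is
\[
\mathcal V(\gamma,R)=\inf\Big\{\frac12\|U_u(T,0)\rho_0-\rho_\Omega\|^2+\frac\gamma2\|u\|_{L^2}^2:\ |u_i(t)|\le R\ \text{ a.e. for all }i\Big\}.
\]

\begin{theorem}\label{ThmOC}
For every density $\rho_0$ and every $\rho_\Omega\in\mathcal E$, there is $C$ such that
\[
\mathcal V(\gamma,R)\le C\big(\gamma^{2/3}+R^{-2}\big)\quad\text{for all }\gamma>0,\ R\ge1.
\]
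\end{theorem}

\begin{proof}
Choose $u\in L^1(0,T;\R^m)$ that vanishes on $(0,T/2)$ and whose state $\rho$ ends at $\rho_\Omega$. We slow this control down. Let $\theta(t)=t$ on $[0,T/2]$, and on $[T/2,T]$ let
\[
\theta'=\lambda\Big(1+\frac{2|u|}{R}\Big),\qquad\lambda=\Big(1+\frac{4\|u\|_{L^1}}{RT}\Big)^{-1}.
\]
Then $\theta(T)=T$ and $\|\theta'-1\|_{L^1}\le C/R$. Put $\tilde u=(u/\theta')\circ\theta^{-1}$. For large $R$ we have $\lambda\ge1/2$, so $|\tilde u|\le R$. Since $\|\tilde u\|_{L^1}=\|u\|_{L^1}$, we get $\|\tilde u\|_{L^2}^2\le CR$.

The function $\rho\circ\theta^{-1}$ solves the state equation with control $\tilde u$ and a source whose norm in $L^1(0,T;L^2(\Omega))$ is
\[
\int_{T/2}^T|1-\theta'|\,\|\nu\Delta\rho+\dv(\rho c)\|\,dt\le\frac CR,
\]
by Proposition \ref{WP}. From \eqref{energy} we obtain $\|U_{\tilde u}(T,0)\rho_0-\rho_\Omega\|\le C/R$. Hence $\mathcal V(\gamma,R)\le C(R^{-2}+\gamma R)$ for large $R$, and the control $0$ extends this bound to all $R>0$. As $\mathcal V$ is nonincreasing in $R$, we may replace $R$ by $\min\{R,\gamma^{-1/3}\}$.
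\end{proof}

\section{Appendix}

We prove Lemma \ref{dense}. The operators $S_h$ and the formulas \eqref{kernel} and \eqref{smooth} are available, since they were obtained without it.

Let $\h$ be the closure of $\g$ in $C^\infty$. It is a Lie algebra. For $X,Z\in\g$ and small $t$, independent of $Z$, the Lie series of $(e^{tX})^*Z$ converges by (H). By continuity and iteration, $\h$ is invariant under $(e^X)^*$ for all $X\in\g$. In particular $S_h\h\subset\h$. We set $K=n+3$.

\medskip
\textbf{1) All finite jets are attained.} This step is classical. In a chart centered at any point, we show that each field $x^\alpha\partial_i$ is the leading term of an element of $\g$. For $|\alpha|\le2$ this is Assumption \ref{rank}(i). For $|\alpha|\ge3$ we use induction and the formulas, with $j\ne i$,
\begin{gather*}
[x_i^2\partial_i,x^{\alpha-e_i}\partial_i]=(\alpha_i-3)x^\alpha\partial_i,\qquad[x_ix_j\partial_i,x^{\alpha-e_j}\partial_i]=(\alpha_i-1)x^\alpha\partial_i,\\
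[x_i^2\partial_j,x_ix_j\partial_i]=x_i^3\partial_i-2x_i^2x_j\partial_j .
\end{gather*}
The first covers $\alpha_i\notin\{0,3\}$. The second covers all other cases except $x_i^3\partial_i$, which is then given by the third. In particular, $\g$ has infinite dimension.

\medskip
\textbf{2) Oscillating elements.} We claim that there are a point $p$, a sequence $h\to0$ and fields $Z_h\in\h$ such that
\begin{equation}\label{osc}
|Z_h(p)|\ge\tfrac14,\qquad\|Z_h\|_{C^k}\le C_kh^{-k},\qquad\Big|\int_M\omega\cdot Z_h\Big|\le Ch^K\|\omega\|_{W^{K,1}}
\end{equation}
for all $k$ and all smooth fields $\omega$.

The products $S_{2^{-j}}S_{2^{-j-1}}\cdots S_{2^{-J}}$ are averages of pullbacks by flows of bounded total time, so they are uniformly bounded on each $C^k$. Moreover $\|(S_h-I)X\|_{C^k}\le Ch\|X\|_{C^{k+1}}$. Hence, as $J\to\infty$, they converge on smooth fields to an operator $T_j$. It satisfies $T_j\h\subset\h$ and $T_j=S_{2^{-j}}T_{j+1}$, and $T_jX\to X$ as $j\to\infty$.

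Fix a small $\epsilon\in(0,1)$, and let $j_0$ be arbitrary. There is a nonzero $X\in\h$ for which
\begin{equation}\label{drop}
\|T_jX\|_{C^0}\le\epsilon\|T_{j+1}X\|_{C^0}
\end{equation}
holds with $j=j_0$. This is clear if $T_{j_0+1}$ is not injective on $\h$. Otherwise $T_{j_0+1}\h$ has infinite dimension, and the compact operator $S_{2^{-j_0}}$ is not bounded below on it.

Since $T_jX\to X$, there is a largest $j\ge j_0$ that satisfies \eqref{drop}. Then $\|T_{j+1}X\|_{C^0}>\epsilon\|T_{j+2}X\|_{C^0}$. Put $h=2^{-j}$ and $Y=T_{j+1}X/\|T_{j+1}X\|_{C^0}$. We have $\|S_hY\|_{C^0}\le\epsilon$. Also, $Y$ is the image under $S_{h/2}$ of a field of norm at most $1/\epsilon$, so $\|Y\|_{C^k}\le C_kh^{-k}$ by \eqref{smooth}.

Let $Z_h=(I-S_h)^KY$. Then $\|Z_h-Y\|_{C^0}\le C\epsilon\le1/2$ for a suitable $\epsilon$, and the second bound in \eqref{osc} holds. The third holds because the adjoint of $I-S_h$ maps $W^{k+1,1}$ to $W^{k,1}$ with norm at most $Ch$. Along a subsequence, the points where $|Z_h|$ is maximal converge to some $p$. They can be written as $g_t(p)$ with $t\to0$. Replacing $Z_h$ by $g_t^*Z_h$ gives \eqref{osc}.

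\medskip
\textbf{3) Localization.} Take a chart centered at $p$. By Assumption \ref{rank}(i), finitely many fields of $\g$ vanish at $p$ and have linear parts that span all matrices. They span $T_xM$ for $x\ne p$ near $p$. By (ii) and compactness, we can complete them to a finite family $V_a\in\g$ that vanishes at $p$ and spans $T_xM$ for every $x\ne p$. Put $f_s=\exp(\sum_as_aV_a)$ and
\[
W_h=\int\tilde\kappa(s)\,f_s^*Z_h\,ds\in\h,
\]
where $\tilde\kappa\ge0$ is smooth, with integral one and small support. Then $|W_h(p)|\ge1/8$ and $\|W_h\|_{C^k}\le C_kh^{-k}$.

For $x=\varrho\xi$ near $p$, with $|\xi|=1$, the map $s\mapsto\varrho^{-1}f_s(\varrho\xi)$ is a submersion near $s=0$, and it is smooth up to $\varrho=0$. The change of variables that led to \eqref{kernel} gives
\[
W_h(x)=\varrho^{-n}\int\tilde{\mathcal K}(\varrho,\xi,y/\varrho)Z_h(y)\,dy,
\]
with $\tilde{\mathcal K}$ smooth and compactly supported in its last variable. This kernel has $W^{K,1}$ norm at most $C\varrho^{-K}$. For $x$ away from $p$, the map $s\mapsto f_s(x)$ is a submersion, and the kernel is uniformly smooth. Thus \eqref{osc} yields $|W_h(x)|\le C(1+\dist(x,p)/h)^{-K}$. Interpolation between $C^0$ and $C^{2k}$ on balls of radius $h$ gives
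\begin{equation}\label{decay}
h^k|\nabla^kW_h(x)|\le C_k\big(1+\dist(x,p)/h\big)^{-K/2}.
\end{equation}
Along a subsequence, $W_h(hy)$ converges in $C^\infty_{\rm loc}(\R^n)$ to a field $W$. We have $W(0)\ne0$, and $W$ and all its derivatives are $O((1+|y|)^{-K/2})$.

\medskip
\textbf{4) The annihilator.} Suppose that $\g$ is not dense in $C^0$. Then some nonzero continuous functional $\mu_0$ on $C^0$ vanishes on $\h$. For small $h$, the functional $\mu_0\circ S_h$ is nonzero and vanishes on $\h$, and by \eqref{kernel} it has a smooth density.

Let $\mathcal N\ne\{0\}$ be the space of functionals with smooth density that vanish on $\h$. In a chart we write them as $X\mapsto\int\mu\cdot X\,dx$. The space $\mathcal N$ is invariant under the maps $g_t$. Hence the set of its common zeros is open as well as closed, and so it is empty. Choose $\mu\in\mathcal N$ with $v=\mu(p)\ne0$.

For $X\in\g$, the functional $Y\mapsto-\mu([X,Y])$ belongs to $\mathcal N$. Its density is $X\cdot\nabla\mu+(DX)^\top\mu+(\dv X)\mu$. By step 1 we can take $X$ with leading term $fw$, where $f$ is a homogeneous polynomial of degree $k+1$ and $w\in\R^n$. The density is then
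\[
(v\cdot w)\nabla f+(w\cdot\nabla f)v+O(|x|^{k+1}).
\]
With $k=0$ and $w=v$, this shows that the elements of $\mathcal N$ take every value at $p$. Next take $v=e_i$, $w=e_j$ with $j\ne i$, and a cubic $f$ with $\partial_jf=|x|^2$. We conclude that, for $k\in\{0,2\}$ and each $i$, there is $\mu_{i,k}\in\mathcal N$ with
\[
\mu_{i,k}(x)=|x|^ke_i+O(|x|^{k+1}).
\]

\medskip
\textbf{5) Contradiction.} Choose $E_i\in\g$ with $E_i(p)=e_i$. The field $h^2[[E_i,W_h],W_h]$ belongs to $\h$. By \eqref{decay}, it is bounded by $C(1+\dist(x,p)/h)^{-K}$. At the point $hy$ it converges to $[\partial_iW,W](y)$. Apply $h^{-n-k}\mu_{i,k}$ to it and sum over $i$. Since $K>n+2$, dominated convergence gives
\[
\int_{\R^n}Q\,dy=\int_{\R^n}|y|^2Q\,dy=0,
\]
where
\[
Q=\sum_i[\partial_iW,W]_i=\sum_{i,j}\partial_iW_j\,\partial_jW_i-W\cdot\nabla\dv W .
\]
Integration by parts shows that $\int Q\,dy=2\int(\dv W)^2dy$, so $\dv W=0$. Then $Q=\sum_{i,j}\partial_i\partial_j(W_iW_j)$, and $\int|y|^2Q\,dy=2\int|W|^2dy$. Hence $W=0$, which contradicts $W(0)\ne0$. \qed

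\end{document}
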